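\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Furstenberg Entropy and Stiffness]{Furstenberg Entropy and Stiffness for $C^1$ Skew Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Skew product, Stationary measure, Furstenberg entropy, Invariance principle.}
\subjclass[2020]{Primary: 37H15; Secondary: 37C40, 37C45}

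\begin{abstract}
We consider invariant measures for skew products whose fibre maps are $C^1$ diffeomorphisms of a closed manifold.
The Furstenberg entropy of such a measure vanishes exactly when the fibre maps carry its conditional measures to one another.
Assuming only a logarithmic moment, we prove that this entropy equals the mean rate of volume contraction along a filtration of the tangent bundle built from the conditional measures.
In particular, a stationary measure for a random walk by $C^1$ diffeomorphisms is invariant unless some invariant subbundle has a negative sum of Lyapunov exponents.
This criterion was previously known for finitely supported walks by $C^\infty$ diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

Let $\theta$ be a measure-preserving transformation, not necessarily invertible, of a standard Borel probability space $(\Omega,\bP)$. Let $M$ be a closed connected Riemannian manifold of dimension $d$, with distance $\rho$. The object of this paper is a Borel skew product
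\[
F(\omega,x)=(\theta\omega,f_\omega x)
\]
on $\Omega\times M$, together with an $F$-invariant probability measure $\eta$ that projects to $\bP$.
We write $\{\eta_\omega\}_{\omega\in\Omega}$ for the disintegration of $\eta$ into probability measures on $M$.
Our only regularity assumption is that there is a Borel function $K\ge1$ with $\log K\in L^1(\eta)$ such that, for almost every $z=(\omega,x)$, the map $f_\omega$ is differentiable at $x$ and
\begin{equation}\label{eq:K}
K(z)^{-1}\rho(x,y)\le\rho(f_\omega x,f_\omega y)\le K(z)\rho(x,y)\quad\text{for all $y\in M$}.
\end{equation}
This holds if the $f_\omega$ are $C^1$ diffeomorphisms and $\log\|Df_\omega^{\pm1}\|_\infty$ are integrable.

The \emph{Furstenberg entropy} of $\eta$ is
\[
h=\int_\Omega H\big((f_\omega)_*\eta_\omega\,\big|\,\eta_{\theta\omega}\big)\,d\bP(\omega),
\]
where $H(\mu|\mu')=\int\log\frac{d\mu}{d\mu'}\,d\mu$ if $\mu\ll\mu'$, and $H(\mu|\mu')=\infty$ otherwise.
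Thus $h\ge0$, with equality if and only if $(f_\omega)_*\eta_\omega=\eta_{\theta\omega}$ almost surely.
The main example is a random walk. Here $\theta$ is a one-sided Bernoulli shift, the fibre maps are independent with law $p$, and $\eta_\omega=\nu$ is a stationary measure, that is, $\nu=\int f_*\nu\,dp(f)$. Then $h=0$ means that $\nu$ is invariant under $p$-almost every $f$. Following Furstenberg~\cite{Fur98}, one speaks of \emph{stiffness} when all stationary measures are invariant.

There are two known ways of proving that $h=0$.
The first is the invariance principle of Ledrappier~\cite{Led86}, Baxendale~\cite{Bax89}, Crauel~\cite{Cra90} and Avila--Viana~\cite{AV10}. It needs very little smoothness, but applies only when no fibre Lyapunov exponent is negative.
The second allows exponents of both signs and lies much deeper. It begins with the theorems of Bourgain--Furman--Lindenstrauss--Mozes~\cite{BFLM11} and Benoist--Quint~\cite{BQ11} for homogeneous actions, and continues with Eskin--Mirzakhani~\cite{EM18} and Brown--Rodriguez Hertz~\cite{BRH17}; see also~\cite{BZ26} for walks close to conservative ones.
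The most general criterion is due to Brown, Eskin, Filip and Rodriguez Hertz~\cite[\S1.1]{BEFR25}: for a finitely supported walk by $C^\infty$ diffeomorphisms, an ergodic stationary measure is invariant unless some measurable invariant subbundle of $TM$ has a negative sum of exponents.
Those authors announce that finite support will be removed in a later version. Smoothness is a more serious matter, since their argument uses Lyapunov charts and normal forms, and neither is available for $C^1$ maps.

Our aim is to settle the $C^1$ case, for every driving measure with a logarithmic moment. We do this by computing $h$. To the conditional measure $\eta_\omega$ we attach a decreasing family of subspaces $E_t(\omega,x)\subset T_xM$, $0<t<1$. These turn out to be invariant under the derivative, and we prove that
\begin{equation}\label{eq:main}
h=-\int_0^1\chi(E_t)\,dt,
\end{equation}
where $\chi(E)$ is the integrated sum of the Lyapunov exponents on $E$.
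The essential point is that $E_t$ is read off from the measure and not from the orbit. For a random walk it therefore depends on $x$ alone, unlike the Oseledets subspaces, and the stiffness criterion follows at once.

As far as we know, \eqref{eq:main} is new even for finitely supported $C^\infty$ walks.
Formulas relating Furstenberg entropy to exponents and dimensions go back to Ledrappier~\cite{Led83}. Mukherjee~\cite{Muk26} treats random diffeomorphisms with a single, negative, exponent.
Brown and Rodriguez Hertz~\cite{BRH26} prove a formula of Ledrappier--Young type~\cite{LY85} for walks by $C^{1+\text{H\"older}}$ diffeomorphisms whose driving measure is discrete with finite entropy. They deduce that $h$ is at most minus the sum of the negative exponents. Formula~\eqref{eq:main} gives this bound without either restriction.
On the other hand, we do not classify the invariant measures, and we do not treat the noncompact manifolds allowed in~\cite{BEFR25}.

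The proof uses no stable manifolds. It borrows three ideas from elsewhere. Averaging the local behaviour of a measure over scales is the method of Furstenberg and of Hochman--Shmerkin~\cite{HS12}. Submodularity of covering numbers and of entropy has been used to prevent loss of dimension in homogeneous dynamics by B\'enard--He~\cite{BH24}, B\'enard--He--Zhang~\cite{BHZ25} and Lin~\cite{Lin25}. The subspaces $E_t$ come from the Harder--Narasimhan construction~\cite{HN75}, known for submodular functions as the principal partition~\cite{Fuj05}.

Section~\ref{sec:mass} describes how the mass of a small convex set depends on its shape, and Section~\ref{sec:filt} constructs the filtration. Neither section uses the invariance of $\eta$.
The main results are Theorem~\ref{thm:formula} in Section~\ref{sec:formula}, which is~\eqref{eq:main}, and Theorem~\ref{thm:stiff} in Section~\ref{sec:stiff}, on stationary measures.

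\section{Mass of small convex sets}
\label{sec:mass}

A \emph{body} in a vector space is a compact convex symmetric set with nonempty interior. We write $|A|$ for the volume of a body $A$, and $\bB$ for the closed unit ball of any Euclidean space. Closed balls in $M$ are denoted by $B(x,r)$.

Let $A\subset T_xM$ be a body. An increasing family $(A_r)_{0<r\le1}$ of Borel subsets of $M$ has \emph{shape $A$ at $x$} if, in a chart, for every $\epsilon>0$ and all sufficiently small $r$,
\[
x+e^{-\epsilon}rA\subset A_r\subset x+e^{\epsilon}rA .
\]
This does not depend on the chart. For instance, $B(x,r)$ has shape $\bB$.

Fix an infinite set $N\subset\bN$. For a function $r\mapsto u_r$ on $(0,1]$, let
\[
\cC_mu=\frac1m\int_0^m u_{e^{-t}}\,dt .
\]
An \emph{averaging sequence} is a sequence $(\cM_n)$ in which $\cM_n$ is a finite convex combination of the $\cC_m$ with $m\in N$, $m\ge n$. We write $\Av u=\lim_n\cM_nu$ when the limit exists. Our functions will be bounded on compact subsets of $(0,1]$, so $\Av u$ depends only on the values at small $r$. If $\lim_{r\to0}u_r$ exists, then it equals $\Av u$.

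\begin{prop}\label{prop:Psi}
There exist an averaging sequence and a Borel set $Z$ with $\eta(Z)=1$ such that, for $z=(\omega,x)\in Z$ and every family $(A_r)$ of shape $A$ at $x$, the limit
\[
\Psi_z(A)=\Av\,\log\frac{\eta_\omega(A_r)}{\eta_\omega(B(x,r))}
\]
exists and depends only on $z$ and $A$. Moreover, for all bodies $A,A'\subset T_xM$:
\begin{itemize}
\item[(a)] $\Psi_z(e^sA)=\Psi_z(A)+s\,\delta(z)$ for $s\in\R$, where $\delta(z)\in[0,d]$ lies between the lower and upper local dimensions of $\eta_\omega$ at $x$;
\item[(b)] if $A\subset A'$, then $0\le\Psi_z(A')-\Psi_z(A)\le\log\big(5^d|A'|/|A|\big)$;
\item[(c)] $\Psi_z(A)+\Psi_z(A')\le\Psi_z(A\cap A')+\Psi_z(A+A')+d\log20$.
\end{itemize}
\end{prop}

The proof rests on two covering estimates.

\begin{lemma}\label{lem:cover}
Let $\mu$ be a finite Borel measure on $\R^d$ and let $A,A'$ be bodies.

\noindent(a) If $A\subset A'$, then
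\[
\int\frac{\mu(x+A')}{\mu(x+A)}\,d\mu(x)\le5^d\frac{|A'|}{|A|}\,\mu(\R^d).
\]
(b) In general,
\[
\int\frac{\mu(x+A)\,\mu(x+A')}{\mu(x+(A\cap A'))\,\mu(x+2(A+A'))}\,d\mu(x)\le10^d\mu(\R^d).
\]
\end{lemma}

\begin{proof}
(a) Fix $y\in\R^d$ and take a maximal family of points $y_j\in y+A'$ such that the sets $y_j+\frac14A$ are disjoint. By comparing volumes, it has at most $5^d|A'|/|A|$ members. The sets $y_j+\frac12A$ cover $y+A'$, and $x+A\supset y_j+\frac12A$ whenever $x\in y_j+\frac12A$. Hence
\begin{equation}\label{eq:cover}
\int_{y+A'}\frac{d\mu(x)}{\mu(x+A)}\le5^d\frac{|A'|}{|A|}.
\end{equation}
Now integrate with respect to $d\mu(y)$.

(b) Write the numerator as the $\mu\times\mu$-measure of the set of pairs $(y,y')$ with $y\in x+A$ and $y'\in x+A'$. For such a pair,
\[
y'\in y+A+A'\subset x+2(A+A').
\]
When $y$ and $y'$ are fixed, $x$ ranges over $(y+A)\cap(y'+A')$, which lies in a translate of $2(A\cap A')$. We integrate first in $x$, using~\eqref{eq:cover} for the bodies $A\cap A'\subset2(A\cap A')$. This bounds the integral by
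\[
10^d\int\!\!\int_{y+A+A'}\frac{d\mu(y')}{\mu(y+A+A')}\,d\mu(y)=10^d\mu(\R^d).\qedhere
\]
\end{proof}

There is a constant $C_M$ such that, for $r>0$ and $k\ge1$, every ball of radius $kr$ in $M$ is covered by at most $C_Mk^d$ balls of radius $r/2$. So the proof of (a) also shows that, for all probability measures $\mu,\mu'$ on $M$,
\begin{equation}\label{eq:coverM}
\int\frac{\mu'(B(x,kr))}{\mu(B(x,r))}\,d\mu(x)\le C_Mk^d .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:Psi}]
We only consider points with $x\in\supp\eta_\omega$. Fix a finite atlas. Given a chart $U$, identify it with an open subset of $\R^d$ and let $\mu_\omega=\eta_\omega|_U$. Let $\cA$ be the countable family of bodies in $\R^d$ that are polytopes with rational vertices. For $A,A'\in\cA$ and $x\in U$, set
\[
u_r^{A,A'}(\omega,x)=\log\frac{\mu_\omega(x+rA')}{\mu_\omega(x+rA)} .
\]
By Lemma~\ref{lem:cover}(a) for the bodies $r(A\cap A')\subset r(A+A')$, the integral of $\exp|u_r^{A,A'}|$ is bounded uniformly in $r>0$. Hence the functions $u_r^{A,A'}$, and with them the averages $\cC_mu^{A,A'}$, are bounded in $L^2(\eta|_{\Omega\times U})$.

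Form the Hilbert direct sum of these spaces over all triples $(U,A,A')$, with positive weights so small that the $\cC_mu^{A,A'}$, $m\in N$, form a bounded sequence in it. Extract a weakly convergent subsequence. By Mazur's lemma, suitable convex combinations of its tails converge in norm, and a subsequence of these converges almost everywhere. This gives an averaging sequence such that all the limits $\Av u^{A,A'}$ exist and are finite almost everywhere.

For rational $q>0$ we have $u_r^{qA,qA'}=u_{qr}^{A,A'}$, and therefore
\[
\|\cC_mu^{qA,qA'}-\cC_mu^{A,A'}\|_2=O(1/m).
\]
So $\Av u^{qA,qA'}=\Av u^{A,A'}$ almost everywhere. Equivalently, $\Av u^{A,qA}$ does not depend on $A$. It is monotone and additive in $\log q$, so it equals $\delta(z)\log q$ for some $\delta(z)\ge0$.

Given a family $(A_r)$ of any shape at $x$ and a rational $q>1$, there is $A'\in\cA$, depending only on the shape and on $q$, such that $x+rA'\subset A_r\subset x+rqA'$ for small $r$. Letting $q\to1$, we see that $\Psi_z(A)$ exists, depends only on the shape $A$, is monotone in $A$, and satisfies the identity in~(a). In particular
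\begin{equation}\label{eq:compare}
A\subset kA'\quad\Longrightarrow\quad\Psi_z(A)\le\Psi_z(A')+\delta(z)\log k ,
\end{equation}
so $\Psi_z(A)$ is continuous in $A$. It is clearly Borel in $z$. Writing $\ell(t)=-\log\eta_\omega(B(x,e^{-t}))$, we have
\begin{equation}\label{eq:telescope}
\cC_m\log\frac{\eta_\omega(B(x,er))}{\eta_\omega(B(x,r))}=\frac1m\int_{m-1}^m\ell(t)\,dt-\frac1m\int_{-1}^0\ell(t)\,dt .
\end{equation}
Hence $\delta(z)=\Psi_z(e\bB)$ lies between the lower and upper limits of $\ell(t)/t$, which are the local dimensions.

It remains to make the estimates of Lemma~\ref{lem:cover} pointwise. Fix $A,A'\in\cA$ and one of the two parts of that lemma. Let $v_r$ be the logarithm of its integrand for $\mu_\omega$, $rA$, $rA'$, and let $C$ be its constant, which is independent of $r$. Let $O\subset U$ be open. Replacing $\mu_\omega$ by $\mu_\omega|_O$ does not alter $v_r(x)$ for $x\in O$ and small $r$, so it does not alter $\Av v$ on $O$. Apply the lemma to $\mu_\omega|_O$, followed by Jensen's inequality and Fatou's lemma. This gives
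\[
\int_Oe^{\Av v}\,d\mu_\omega\le C\mu_\omega(O).
\]
Since $O$ is arbitrary, outer regularity implies that $\Av v\le\log C$ almost everywhere.

Part (a) of the lemma now gives (b) for bodies in $\cA$, and hence for all bodies by continuity. Taking $A'=e^sA$ with $s\to\infty$ shows that $\delta(z)\le d$. In the same way, part (b) of the lemma gives (c), since $d\log10+\delta(z)\log2\le d\log20$.
\end{proof}

The averaging sequence is fixed from now on. Let $\Omega_0$ be the full measure set of $\omega$ such that $(\omega,x)\in Z$ for $\eta_\omega$-almost every $x$. We finish this section by showing that $\Psi$ transforms naturally.

\begin{lemma}\label{lem:natural}
Let $\omega,\omega'\in\Omega_0$ and let $f:M\to M$ be a Borel map with $f_*\eta_\omega\ll\eta_{\omega'}$. Suppose that, at $\eta_\omega$-almost every $x$, the map $f$ is differentiable and satisfies the inequalities~\eqref{eq:K} with some constant. Then, for $\eta_\omega$-almost every $x$ and all bodies $A\subset T_xM$,
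\[
\Psi_{(\omega',fx)}(D_xf\,A)=\Psi_{(\omega,x)}(A)-\Psi_{(\omega,x)}\big((D_xf)^{-1}\bB\big).
\]
\end{lemma}

We use the Besicovitch differentiation theorem~\cite[\S\S2.8--2.9]{Fed69}. If $\mu,\mu'$ are finite Borel measures on $M$, or on $\R^d$ with any norm, then $\mu'(B(y,r))/\mu(B(y,r))$ converges as $r\to0$, for $\mu$-almost every $y$, to the density of the absolutely continuous part of $\mu'$ with respect to $\mu$.

\begin{proof}
By~\eqref{eq:K}, $D=D_xf$ is invertible, and a point whose image is within $O(r)$ of $fx$ is itself within $O(r)$ of $x$. At such points $f$ agrees with its linearisation up to $o(r)$. Hence, if $(A_r)$ has shape $A$ at $y=fx$, then $(f^{-1}A_r)$ has shape $D^{-1}A$ at $x$.

Work in a chart around $y$. For $f_*\eta_\omega$-almost every $y$ and every $A\in\cA$,
\[
\frac{\eta_\omega(f^{-1}(y+rA))}{\eta_{\omega'}(y+rA)}\longrightarrow\frac{df_*\eta_\omega}{d\eta_{\omega'}}(y)\in(0,\infty).
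\]
The limit does not depend on $A$. So $\Psi_{(\omega,x)}(D^{-1}A)-\Psi_{(\omega',y)}(A)$ is the same for all $A\in\cA$, and by continuity for all bodies. Its value is found by taking $A=\bB$.
\end{proof}

\section{The filtration}
\label{sec:filt}

We keep the notation of Section~\ref{sec:mass}. For a linear isomorphism $L$ between Euclidean spaces and a subspace $W$, let $J(L|W)$ be the factor by which $L$ multiplies volume on $W$, with $J(L|0)=1$. A sequence of isomorphisms $L_n:T_xM\to V_n$ onto Euclidean spaces is \emph{regular} if there are a basis $e_1,\dots,e_d$ and real numbers $\lambda_1\le\dots\le\lambda_d$ with
\[
\frac1n\log\|L_ne_i\|\to\lambda_i,\qquad\frac1n\log J(L_n|T_xM)\to\lambda_1+\dots+\lambda_d .
\]

\begin{prop}\label{prop:filt}
After removing a null set from $Z$, there are subspaces $E_t(z)\subset T_xM$, for $z=(\omega,x)\in Z$ and $0<t<1$, which are Borel in $(t,z)$, decrease with $t$, and have the following properties.
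\begin{itemize}
\item[(a)] $\int_0^1\dim E_t(z)\,dt=\delta(z)$.
\item[(b)] In the situation of Lemma~\ref{lem:natural}, $D_xf\,E_t(\omega,x)=E_t(\omega',fx)$ for $\eta_\omega$-almost every $x$ and all $t$.
\item[(c)] For every regular sequence $(L_n)$ on $T_xM$,
\[
\limsup_{n\to\infty}\frac1n\Big(\Psi_z(L_n^{-1}\bB)+\int_0^1\log J(L_n|E_t(z))\,dt\Big)\le0 .
\]
\end{itemize}
\end{prop}

We need two lemmas. Fix $z\in Z$ and write $V=T_xM$. Given a basis $e_1,\dots,e_d$ of $V$ and $s\in\R^d$, let
\[
Q(s)=\Big\{\sum_ia_ie_i:|a_i|\le e^{s_i}\Big\},\qquad\psi(s)=\Psi_z(Q(s)).
\]
Let $\one_i\in\R^d$ consist of $i$ ones followed by zeros, and let $\one=\one_d$. Write $\wedge$ and $\vee$ for the coordinatewise minimum and maximum. We have $Q(s)\cap Q(s')=Q(s\wedge s')$ and $Q(s)+Q(s')\subset2Q(s\vee s')$. So Proposition~\ref{prop:Psi} gives
\begin{equation}\label{eq:box}
\begin{gathered}
\psi(s)+\psi(s')\le\psi(s\wedge s')+\psi(s\vee s')+d\log40,\\
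\psi(s+a\one)=\psi(s)+a\,\delta(z)\quad\text{for $a\in\R$}.
\end{gathered}
\end{equation}
The first lemma defines the dimension of the measure along a subspace.

\begin{lemma}\label{lem:delta}
For every subspace $W\subset V$, the limit
\[
\delta_z(W)=\lim_{a\to\infty}\frac1a\Psi_z\big(\bB+e^a(\bB\cap W)\big)
\]
exists. It is upper semicontinuous on each Grassmannian, with $\delta_z(0)=0$ and $\delta_z(V)=\delta(z)$. Moreover:
\begin{itemize}
\item[(a)] if $W\subset W'$, then $0\le\delta_z(W')-\delta_z(W)\le\dim W'-\dim W$;
\item[(b)] $\delta_z(W)+\delta_z(W')\le\delta_z(W\cap W')+\delta_z(W+W')$ for all $W,W'$;
\item[(c)] for any basis, if $W_i$ is the span of $e_1,\dots,e_i$ and $s_1\ge\dots\ge s_d$, then
\[
\limsup_{n\to\infty}\frac{\psi(ns)}n\le\sum_{i<d}(s_i-s_{i+1})\delta_z(W_i)+s_d\,\delta(z).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma_W(a)=\Psi_z(\bB+e^a(\bB\cap W))\ge0$ for $a\ge0$. Take a basis whose first $i$ vectors span $W$. By~\eqref{eq:compare}, $\sigma_W(a)-\psi(a\one_i)$ is bounded uniformly in $a$, and the bound depends only on $d$ if the basis is orthonormal.

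For $a,b\ge0$, apply~\eqref{eq:box} to $(a+b)\one_i$ and $a\one$. Their minimum is $a\one_i$ and their maximum is $a\one+b\one_i$, so
\[
\psi((a+b)\one_i)+\psi(0)\le\psi(a\one_i)+\psi(b\one_i)+d\log40 .
\]
Using an orthonormal basis, we find that $\sigma_W+C$ is subadditive for some $C$ depending only on $d$. Hence the limit exists and equals $\inf_{a>0}(\sigma_W(a)+C)/a$. This is an infimum of continuous functions of $W$, so it is upper semicontinuous. The values at $0$ and $V$ are clear.

Part (a) follows from Proposition~\ref{prop:Psi}(b), since the volume of $\bB+e^a(\bB\cap W)$ is comparable to $e^{a\dim W}$.

For (b), choose a basis containing bases of both $W$ and $W'$. Apply~\eqref{eq:box} to $a$ times the indicator vectors of these two subsets of the basis, divide by $a$, and let $a\to\infty$.

For (c), let $s^{(i)}=s\wedge s_i\one$, so that $s^{(1)}=s$ and $s^{(d)}=s_d\one$. For $i<d$,
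\[
s^{(i)}\wedge s_{i+1}\one=s^{(i+1)},\qquad s^{(i)}\vee s_{i+1}\one=s_{i+1}\one+(s_i-s_{i+1})\one_i .
\]
By~\eqref{eq:box},
\[
\psi(ns^{(i)})\le\psi(ns^{(i+1)})+\psi(n(s_i-s_{i+1})\one_i)+O(1).
\]
Sum over $i$, divide by $n$, and let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:HN}
For $0<t<1$, among the subspaces of $V$ that maximise
\[
g_t(W)=\delta_z(W)-t\dim W
\]
there is one, denoted $E_t(z)$, which contains all the others. It decreases with $t$, and for every subspace $W$,
\[
\delta_z(W)\le\int_0^1\dim(W\cap E_t(z))\,dt,
\]
with equality for $W=V$.
\end{lemma}

\begin{proof}
The maximum is attained, by upper semicontinuity. By Lemma~\ref{lem:delta}(b),
\[
g_t(U)+g_t(U')\le g_t(U\cap U')+g_t(U+U').
\]
So the sum of two maximisers is a maximiser, and $E_t=E_t(z)$ exists. Taking $U'=E_t$ in this inequality, we see that
\begin{equation}\label{eq:inside}
g_t(U)\ge g_t(U\cap E_t)\quad\Longrightarrow\quad U\subset E_t ,
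\end{equation}
because $U+E_t$ is then a maximiser.
If $t<t'$ and $U=E_{t'}$, then
\[
g_t(U)-g_t(U\cap E_t)\ge g_{t'}(U)-g_{t'}(U\cap E_t)\ge0 ,
\]
so $E_{t'}\subset E_t$.

Now fix $W$ and let $m(t)=\max_{U\subset W}g_t(U)$ for $0\le t\le1$. This is a maximum of at most $d+1$ affine functions of $t$. By Lemma~\ref{lem:delta}(a), $m(0)=\delta_z(W)$ and $m(1)=0$. Where $m$ is differentiable, $-m'(t)=\dim U$ for any $U\subset W$ attaining the maximum. By~\eqref{eq:inside}, such a $U$ lies in $W\cap E_t$, and when $W=V$ we may take $U=E_t$. Integrating over $t$ gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:filt}]
The function $(z,W)\mapsto\delta_z(W)$ is Borel. Hence the functions $\beta_k(z)=\max_{\dim W=k}\delta_z(W)$ are universally measurable, and they become Borel when a null set is removed from $Z$. Let $k$ be the largest integer maximising $\beta_k(z)-tk$. Then $E_t(z)$ is the unique $k$-dimensional subspace with $\delta_z(W)=\beta_k(z)$. So $(t,z)\mapsto E_t(z)$ has a Borel graph, and is therefore Borel.

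Part (a) is contained in Lemma~\ref{lem:HN}.

For (b), let $D=D_xf$. Each of the bodies $D(\bB+e^a(\bB\cap W))$ and $\bB+e^a(\bB\cap DW)$ lies in a multiple of the other, by a factor independent of $a$. By Lemma~\ref{lem:natural} and~\eqref{eq:compare}, $\delta_{(\omega',fx)}(DW)=\delta_{(\omega,x)}(W)$ for all $W$. This implies (b).

For (c), use the basis in the definition of a regular sequence. If $v=\sum a_ie_i$ and $\|L_nv\|\le1$, then Cramer's rule gives
\[
|a_i|\le\frac{\prod_{j\ne i}\|L_ne_j\|}{\|L_ne_1\wedge\dots\wedge L_ne_d\|}=e^{-n\lambda_i+o(n)} .
\]
Hence $L_n^{-1}\bB\subset e^{o(n)}Q(-n\lambda)$. Let $k_i(t)=\dim(W_i\cap E_t(z))$, with $k_0(t)=0$. By~\eqref{eq:compare}, Lemma~\ref{lem:delta}(c) and Lemma~\ref{lem:HN},
\begin{align*}
\limsup_{n\to\infty}\frac1n\Psi_z(L_n^{-1}\bB)
&\le\int_0^1\Big(\sum_{i<d}(\lambda_{i+1}-\lambda_i)k_i(t)-\lambda_dk_d(t)\Big)\,dt\\
&=-\int_0^1\sum_{i=1}^d\lambda_i\big(k_i(t)-k_{i-1}(t)\big)\,dt .
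\end{align*}
Here the equality case of Lemma~\ref{lem:HN} takes care of the term in $\lambda_d$, whatever its sign.

On the other hand, $E_t(z)$ has a basis with one vector in $W_i\setminus W_{i-1}$ for each $i$ such that $k_i(t)>k_{i-1}(t)$. By Hadamard's inequality,
\[
\limsup_{n\to\infty}\frac1n\log J(L_n|E_t(z))\le\sum_{i=1}^d\lambda_i\big(k_i(t)-k_{i-1}(t)\big).
\]
Since $t\mapsto E_t(z)$ takes finitely many values, we may integrate this over $t$. Adding the two estimates proves (c).
\end{proof}

\section{Entropy formula}
\label{sec:formula}

We now use the invariance of $\eta$ and assumption~\eqref{eq:K}. For $z=(\omega,x)$, write $D_z=D_xf_\omega$ and $D_z^n=D_{F^{n-1}z}\cdots D_z$. Then $\|D_z^{\pm1}\|\le K(z)$. We need the Oseledets theorem~\cite{Ose68} in the following form: if a cocycle of isomorphisms over a probability-preserving transformation has integrable log norm and inverse log norm, then the sequence of its iterates is regular at almost every point.

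A measurable family of subspaces $E(z)\subset T_xM$ is \emph{invariant} if $D_zE(z)=E(Fz)$ almost everywhere. Its dimension need not be constant. For such a family we set
\[
\chi(E)=\int\log J(D_z|E(z))\,d\eta(z).
\]
This is the integral of the sum of the Lyapunov exponents on $E$. Our first main result is:

\begin{theorem}\label{thm:formula}
The Furstenberg entropy $h$ is finite, each family $E_t$ is invariant, and
\[
h=-\int_0^1\chi(E_t)\,dt .
\]
In particular, $(f_\omega)_*\eta_\omega=\eta_{\theta\omega}$ almost surely if and only if $\int_0^1\chi(E_t)\,dt\ge0$.
\end{theorem}

\begin{rmk}
(a) Let $\lambda_i(z)$ now denote the distinct Lyapunov exponents, with multiplicities $m_i(z)$. Let $\gamma_i(z)$ be the integral over $t$ of the multiplicity of $\lambda_i(z)$ in $E_t(z)$. Then the theorem takes the Ledrappier--Young form
\[
h=-\int\sum_i\gamma_i\lambda_i\,d\eta,\qquad0\le\gamma_i\le m_i,\qquad\sum_i\gamma_i=\delta .
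\]
Consequently $h\le\int\sum_{\lambda_i<0}m_i|\lambda_i|\,d\eta$. This is the bound of~\cite[Corollary~2.10]{BRH26}, now under assumption~\eqref{eq:K} alone.

\noindent(b) If the $\eta_\omega$ are absolutely continuous, then $\delta=d$ and $E_t=TM$. We recover the identity $h=-\chi(TM)$, found for stochastic flows in~\cite{Bax89}.

\noindent(c) We do not claim that $\delta$ and $E_t$ are independent of the averaging sequence. The formula holds for every sequence provided by Proposition~\ref{prop:Psi}.
\end{rmk}

The first step of the proof expresses $h$ in terms of $\Psi$.

\begin{lemma}\label{lem:h}
The function $c(z)=\Psi_z(D_z^{-1}\bB)$ is integrable, and $h=\int c\,d\eta$.
\end{lemma}

\begin{proof}
Let $\eta'_\omega=(f_\omega)_*\eta_\omega$. For $z=(\omega,x)$ and $y=f_\omega x$, define
\[
R_r(z)=\log\frac{\eta'_\omega(B(y,r))}{\eta_\omega(B(x,r))},\qquad
I_r(z)=\log\frac{\eta'_\omega(B(y,r))}{\eta_{\theta\omega}(B(y,r))} .
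\]
As in the proof of Lemma~\ref{lem:natural}, the family $f_\omega^{-1}B(y,r)$ has shape $D_z^{-1}\bB$ at $x$. So $\Av R=c$ almost everywhere.

On the set $Z_j=\{2^{j-1}\le K<2^j\}$, $j\ge1$, assumption~\eqref{eq:K} gives
\[
B(x,2^{-j}r)\subset f_\omega^{-1}B(y,r)\subset B(x,2^jr).
\]
By~\eqref{eq:coverM}, $\int_{Z_j}e^{|R_r|}\,d\eta\le C_M4^{jd}$. Summing over $j$, we find that $\int e^{|R_r|}K^{-2d-1}\,d\eta$ is bounded uniformly in $r$. Since $\log K$ is integrable, the family $(R_r)$ is uniformly integrable, and so are its averages. Hence $c$ is integrable and
\begin{equation}\label{eq:intc}
\int c\,d\eta=\Av\int R_r\,d\eta .
\end{equation}

Next, let $\phi_r(z)=\log\eta_\omega(B(x,r))\le0$. By~\eqref{eq:coverM} with $k$ large, $e^{-\phi_r}$ is integrable, and hence so is $\phi_r$. Since $I_r=R_r+\phi_r-\phi_r\circ F$ and $\eta$ is invariant,
\begin{equation}\label{eq:IR}
\int I_r\,d\eta=\int R_r\,d\eta .
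\end{equation}

By the differentiation theorem, $I_r$ converges almost everywhere to a function $I$ with values in $(-\infty,\infty]$. It is infinite on the part of $\eta'_\omega$ that is singular with respect to $\eta_{\theta\omega}$, and elsewhere it is the logarithm of the density of the remaining part. Thus $\int I\,d\eta=h$.
By~\eqref{eq:coverM},
\[
\int e^{-I_r}\,d\eta=\iint\frac{\eta_{\theta\omega}(B(y,r))}{\eta'_\omega(B(y,r))}\,d\eta'_\omega(y)\,d\bP(\omega)\le C_M .
\]
So the negative parts of the $I_r$ are uniformly integrable. Fatou's lemma and~\eqref{eq:IR} now show that $h<\infty$. In particular $\eta'_\omega\ll\eta_{\theta\omega}$ almost surely, and $I$ is integrable. Using~\eqref{eq:coverM} once more,
\[
\int e^{I_r-I}\,d\eta\le\iint\frac{\eta'_\omega(B(y,r))}{\eta_{\theta\omega}(B(y,r))}\,d\eta_{\theta\omega}(y)\,d\bP(\omega)\le C_M .
\]
So the positive parts of the $I_r$ are uniformly integrable too, and $\int I_r\,d\eta\to h$ as $r\to0$. The lemma follows from~\eqref{eq:intc} and~\eqref{eq:IR}.
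\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Since $h<\infty$, Lemma~\ref{lem:natural} and Proposition~\ref{prop:filt}(b) apply for almost every $\omega$, with $f=f_\omega$ and $\omega'=\theta\omega$. Iterating them, we obtain for almost every $z$, and all $n$, $t$ and $A$,
\begin{equation}\label{eq:cocycle}
\Psi_{F^nz}(D_z^nA)=\Psi_z(A)-\sum_{j=0}^{n-1}c(F^jz),\qquad D_z^nE_t(z)=E_t(F^nz).
\end{equation}
Define the integrable function
\[
b(z)=c(z)+\int_0^1\log J(D_z|E_t(z))\,dt .
\]
By Lemma~\ref{lem:h}, we have to show that $\int b\,d\eta=0$. We apply Proposition~\ref{prop:filt}(c) once in each direction of time.

First let $L_n=D_z^n$. This sequence is regular for almost every $z$. Taking $A=L_n^{-1}\bB$ in~\eqref{eq:cocycle} gives
\[
\Psi_z(L_n^{-1}\bB)+\int_0^1\log J(L_n|E_t(z))\,dt=\sum_{j=0}^{n-1}b(F^jz).
\]
By Proposition~\ref{prop:filt}(c) and the ergodic theorem, $\int b\,d\eta\le0$.

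Now pass to the natural extension of $(F,\eta)$. Its points are the sequences $(z_0,z_{-1},\dots)$ with $Fz_{-j-1}=z_{-j}$. Let $L_n=(D^n_{z_{-n}})^{-1}$. These are the iterates of a cocycle over the inverse of the natural extension, so they too form a regular sequence almost surely. Taking $z=z_{-n}$ and $A=\bB$ in~\eqref{eq:cocycle} gives
\[
\Psi_{z_0}(L_n^{-1}\bB)+\int_0^1\log J(L_n|E_t(z_0))\,dt=-\sum_{j=1}^{n}b(z_{-j}).
\]
By Proposition~\ref{prop:filt}(c) and the ergodic theorem, $\int b\,d\eta\ge0$.
\end{proof}

\section{Stiffness}
\label{sec:stiff}

Finally we specialise to random walks. Let $p$ be a Borel probability measure on $\Diff^1(M)$ such that
\[
\int\log\max\big\{\|Df\|_\infty,\|Df^{-1}\|_\infty\big\}\,dp(f)<\infty ,
\]
and let $\nu$ be a $p$-stationary probability measure, not necessarily ergodic. The previous sections apply to the shift on $\Omega=\Diff^1(M)^{\bN}$, with $\bP=p^{\bN}$, with $f_\omega$ the first coordinate of $\omega$, and with $\eta=\bP\times\nu$. The Furstenberg entropy is $h=\int H(f_*\nu|\nu)\,dp(f)$.

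An \emph{invariant subbundle} is a measurable family $E(x)\subset T_xM$, depending on $x$ only, such that $D_xf\,E(x)=E(fx)$ for $p\times\nu$-almost every $(f,x)$. Our second main result is:

\begin{theorem}\label{thm:stiff}
(a) There are invariant subbundles $E_t$, $0<t<1$, decreasing with $t$, such that $h=-\int_0^1\chi(E_t)\,dt$. They are preserved, $\nu$-almost everywhere, by every $C^1$ diffeomorphism $g$ with $g_*\nu\ll\nu$.

\noindent(b) If $\chi(E)\ge0$ for every invariant subbundle $E$, then $f_*\nu=\nu$ for every $f\in\supp p$.

\noindent(c) Suppose that the only invariant subbundles are $0$ and $TM$, up to null sets, and that $\chi(TM)\ne0$. Then the information dimension of $\nu$ exists and is given by
\[
\lim_{r\to0}\frac{\int\log\nu(B(x,r))\,d\nu(x)}{\log r}=-\frac{d\cdot h}{\chi(TM)} .
\]
\end{theorem}

\begin{proof}
(a) Fix $\omega'\in\Omega_0$ and put $E_t(x)=E_t(\omega',x)$. Proposition~\ref{prop:filt}(b), applied to the identity map, shows that $E_t(\omega,x)=E_t(x)$ almost everywhere. The first assertion is now Theorem~\ref{thm:formula}. The second is Proposition~\ref{prop:filt}(b) applied to $g$.

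(b) By (a), $h\le0$. Hence $f_*\nu=\nu$ for $p$-almost every $f$, and this is a closed condition on $f$.

(c) Let $S(t)=-\int\log\nu(B(x,e^{-t}))\,d\nu(x)$. This function is nondecreasing, and $S(t)-S(t-1)$ is bounded by~\eqref{eq:coverM}. Let $\alpha$ be any limit point of $S(m)/m$, $m\in\bN$. Choose the set $N$ in Section~\ref{sec:mass} so that $S(m)/m\to\alpha$ along $N$. The functions~\eqref{eq:telescope} are bounded in $L^2$, by~\eqref{eq:coverM}, and their integrals are $S(m)/m+O(1/m)$. Hence $\int\delta\,d\eta=\alpha$.

By hypothesis each $E_t$ is $0$ or $TM$. By Proposition~\ref{prop:filt}(a), the second case occurs for a set of $t$ of measure $\alpha/d$. So (a) gives $h=-\alpha\chi(TM)/d$. This determines $\alpha$, and the limit follows.
\end{proof}

We conclude with a consequence whose hypotheses do not mention $\nu$. It shows that stiffness is quantitatively stable under dissipation. Let $p^{*n}$ be the law of a composition of $n$ independent maps. Call a subspace $W\subset T_xM$ \emph{noncontracted} if
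\[
\liminf_{n\to\infty}\frac1n\int\log J(D_xf|W)\,dp^{*n}(f)\ge0 .
\]
This is weaker than the uniform expansion condition of~\cite{BEFR25}.

\begin{cor}\label{cor:stable}
(a) Suppose that every proper subspace of every tangent space is noncontracted. Let $\epsilon\ge0$ be such that $\int\log J(D_xf|T_xM)\,dp(f)\ge-\epsilon$ for all $x$. Then every stationary measure satisfies $h\le\epsilon$ and, in the total variation norm,
\[
\int\|f_*\nu-\nu\|^2\,dp(f)\le2\epsilon .
\]
(b) Suppose that $p$-almost every $f$ preserves a given symplectic form and that every isotropic subspace is noncontracted. Then every stationary measure is invariant.
\end{cor}

\begin{proof}
For an invariant subbundle $E$ and any $n$, stationarity gives
\[
\chi(E)=\int\Big(\frac1n\int\log J(D_xf|E(x))\,dp^{*n}(f)\Big)\,d\nu(x).
\]
The integrand is bounded uniformly in $n$ and $x$. By Fatou's lemma, $\chi(E)\ge0$ if the fibres of $E$ are noncontracted.

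(a) Let $E$ be any invariant subbundle and let $X=\{x:E(x)=T_xM\}$. This set is invariant. Its contribution to $\chi(E)$ is at least $-\epsilon\nu(X)$. The contribution of its complement is nonnegative, by the previous paragraph applied to the subbundle equal to $0$ on $X$ and to $E$ elsewhere. So $\chi(E)\ge-\epsilon$, and Theorem~\ref{thm:stiff}(a) gives $h\le\epsilon$. The second estimate follows from Pinsker's inequality $\|\mu-\mu'\|^2\le2H(\mu|\mu')$.

(b) Let $E$ be an invariant subbundle and let $E'$ be the kernel of the restriction of the symplectic form to $E$. Then $E'$ is invariant and isotropic, so $\chi(E')\ge0$. The form induces an invariant volume on $E/E'$. Hence $\log J(D_z|E)-\log J(D_z|E')$ has the form $v\circ F-v$ with $v$ measurable. It is integrable and its Birkhoff averages tend to zero in measure, so its integral vanishes. Thus $\chi(E)=\chi(E')\ge0$, and Theorem~\ref{thm:stiff}(b) applies.
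\end{proof}

\end{document}
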